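\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Tm}{Theorem}[section]
\newtheorem{La}[Tm]{Lemma}
\newtheorem{Pn}[Tm]{Proposition}
\newtheorem{Ex}[Tm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\tp}{^{\top}}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\epf}{\hfill$\Box$\bigskip}

\begin{document}

\title{Non-denseness of dominated splittings for analytic cocycles
with three or more frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over any Diophantine translation of a torus of dimension at least three, every
homotopy class of $SL(m,\C)$-valued cocycles is shown to contain an open set of
analytic cocycles that have simple Lyapunov spectrum and no dominated splitting.
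In particular, uniform hyperbolicity is not dense among the analytic $SL(2,\C)$
cocycles that are homotopic to a constant and have a positive exponent. Thus the
one-frequency density theorem of Avila, Jitomirskaya and Sadel fails even where
there is no obstruction from the homotopy class. As an application, we obtain
open sets in the spectra of non-selfadjoint quasi-periodic Schr\"odinger
operators.
\end{abstract}

\section{Introduction}

Let $\T^d=\R^d/\Z^d$, and let $|h|$ denote the distance from $h\in\T^d$ to $0$.
Fix a {\em Diophantine} vector $\alpha\in\T^d$: for some $\kappa,\tau>0$,
\begin{equation}\label{dio}
{\rm dist}(\xi\cdot\alpha,\Z)\ge\kappa|\xi|^{-\tau},
\qquad \xi\in\Z^d\setminus\{0\}.
\end{equation}
Almost every vector is of this kind. Note that (\ref{dio}) gives
$|j\alpha|\ge\kappa|j|^{-\tau}$ for nonzero integers $j$.

For $r>0$ put $\Omega_r=\{z\in\C^d/\Z^d:|{\rm Im}\,z|<r\}$. We denote by
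$\cA_r^{m\times m}$ the Banach space of bounded holomorphic $m\times m$ matrix
functions on $\Omega_r$, with $\|A\|_r=\sup\|A(z)\|$. An element $A$ of this
space defines an analytic {\em cocycle} with $d$ frequencies, whose iterates are
\[
A_n(z)=A(z+(n-1)\alpha)\cdots A(z+\alpha)A(z).
\]
Its {\em Lyapunov exponents} $L_1\ge\dots\ge L_m$ are determined by
\[
L_1+\dots+L_\nu=\lim_{n\to\infty}\frac1n\int_{\T^d}
\log\|\Lambda^\nu A_n(x)\|\,dx .
\]
The Lyapunov spectrum is {\em trivial} if all the exponents are equal, and
{\em simple} if they are distinct.

Suppose that $A$ is invertible on $\T^d$, and let $1\le\nu<m$. The cocycle is
{\em $\nu$-dominated} if there is a continuous splitting
$\C^m=F^+(x)\oplus F^-(x)$, $x\in\T^d$, with $\dim F^+=\nu$ and
$A(x)F^\pm(x)=F^\pm(x+\alpha)$, such that for some $n\ge1$
\[
|A_n(x)u|>|A_n(x)v|\quad\mbox{for all $x$ and all unit vectors }
u\in F^+(x),\ v\in F^-(x).
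\]
This implies $L_\nu>L_{\nu+1}$. For $SL(2,\C)$ cocycles, domination is the same
as uniform hyperbolicity.

For generic continuous cocycles the converse holds: the Oseledets splitting is
trivial or dominated (Bochi and Viana \cite{BV}). Avila, Jitomirskaya and Sadel
\cite{AJS}, extending the global theory of \cite{Av}, proved that for $d=1$ the
same alternative holds on an open dense set of complex {\em analytic} cocycles.
Duarte and Klein \cite{DK} showed that this does not extend to higher
dimensional tori. They found cocycles with nontrivial Lyapunov spectrum whose
homotopy classes contain no dominated cocycle.

An obstruction of that type says nothing about a class that does contain
dominated cocycles. The main such class is that of the constants, which includes
all Schr\"odinger cocycles. One is left with the following question.
{\em Is the homotopy class the only obstruction? In particular, is every
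analytic cocycle that is homotopic to a constant and has nontrivial Lyapunov
spectrum a limit of dominated ones?}

We know of no answer in the literature. The examples of Herman \cite{He} are
stable under real perturbations only, as \cite{AJS} shows. Goldstein, Schlag and
Voda \cite{GSV} found intervals in the spectra of real multi-frequency
Schr\"odinger operators, but the corresponding cocycles become uniformly
hyperbolic as soon as the energy leaves the real axis.

We prove that the answer is negative for all $d\ge3$ and $m\ge2$, and in every
homotopy class (Theorem \ref{main}).

The proof follows, through a sequence of scales, a curve on which the direction
expanded by the past is annihilated by the future. Inductions on such critical
points go back to Young \cite{Yo}. From \cite{GSV} we take the idea of carrying
along a nonresonance condition for {\em all} translates of the critical set, with
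a separate argument for very short translates. We also use a form of the
avalanche principle \cite{GS,DKb}, and we count visits to algebraic sets in the
manner of \cite{BG,Bo}. The versions needed here are proved in full.

Vectors in $\C^m$ are columns, $e_1,\dots,e_m$ is the standard basis, and $\pi_X$
is the orthogonal projection onto $\C X$. The letters $C,c$ denote positive
constants that may change from line to line.

\section{Description of results}

\begin{Tm}\label{main}
Let $d\ge3$, $m\ge2$, $r>0$, and let $\alpha$ be Diophantine. Every homotopy
class of maps $\T^d\to SL(m,\C)$ contains an element of $\cA_r^{m\times m}$ with
a neighborhood in $\cA_r^{m\times m}$ in which every cocycle has simple Lyapunov
spectrum and is not $\nu$-dominated for any $\nu=1,\dots,m-1$.
\end{Tm}

In particular, there are open sets of null-homotopic, nonuniformly hyperbolic
analytic $SL(2,\C)$ cocycles.

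The theorem rests on a geometric criterion. Let $b:\T^d\to\C$ be smooth. We call
a connected component $Z$ of $b^{-1}(0)$ {\em solitary} if $db$ has real rank two
at every point of $Z$, and
\[
Z+h\not\subset b^{-1}(0)\qquad\mbox{for all } h\in\T^d\setminus\{0\}.
\]
Such a component is a compact submanifold of codimension two.

\begin{Tm}\label{rankone}
Let $\alpha$ be Diophantine, $m\ge2$, and $R=e_1Y_0\tp\in\cA_r^{m\times m}$,
where the vector function $Y_0$ has no zeros on $\T^d$. Assume that the zero set
of $b=Y_0\tp e_1$ in $\T^d$ has a solitary component. Then every $M$ in some
neighborhood of $R$ has $L_1(M)>L_2(M)$ and the following property: for each
$\eta>0$ there are $x\in\T^d$ and $n\ge1$ with
\begin{equation}\label{drop}
\|M_{2n}(x-n\alpha)\|<\eta\,\|M_n(x)\|\,\|M_n(x-n\alpha)\|.
\end{equation}
\end{Tm}

No function on $\T^2$ has a solitary component. It would be the only zero and
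would have index $\pm1$, whereas the indices add up to $0$. Our method therefore
does not decide the case $d=2$. Nor do we treat non-Diophantine vectors.

Section 3 deals with solitary components, and Section 4 gives an explicit
example. Section 5 contains three estimates, which are used in Section 6 to prove
Theorem \ref{rankone}. Theorem \ref{main} is deduced in Section 7. The
application to Schr\"odinger operators is in Section 8.

\section{Solitary components}

\begin{La}\label{points}
Let $b$ be smooth and let $Z$ be a solitary component of its zero set. There are
finitely many points $p_i\in Z$ and $c>0$ such that
\begin{equation}\label{pts}
\max_i|b(p_i+h)|\ge c|h|,\qquad h\in\T^d.
\end{equation}
If $\tilde b$ is sufficiently $C^1$-close to $b$, and $\tilde p_i$ are zeros of
$\tilde b$ sufficiently close to $p_i$, then {\rm(\ref{pts})} holds for
$\tilde b,\tilde p_i$ with the constant $c/2$. In particular, having a solitary
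component is a $C^1$-open condition.
\end{La}

\pf Let $\theta\in\R^d$ be a unit vector. If $db(p)\theta=0$ for all $p\in Z$,
then the constant field $\theta$ is tangent to $Z$. Hence $Z+t\theta=Z$ for all
real $t$, which is excluded. By compactness of the unit sphere, finitely many
points of $Z$ satisfy $\max_i|db(p_i)\theta|\ge c$ for all $\theta$. This gives
(\ref{pts}) near $h=0$. For each remaining $h$ there is $p\in Z$ with
$b(p+h)\ne0$, and by compactness finitely many further points suffice.

The function $h\mapsto\tilde b(\tilde p_i+h)-b(p_i+h)$ vanishes at $0$ and has a
small Lipschitz constant. This proves the second assertion. Finally, by the
implicit function theorem, $\tilde b^{-1}(0)$ has a component of regular points
that is close to $Z$. Taking the $\tilde p_i$ on it shows that it is solitary.
\epf

\begin{La}\label{arc}
Suppose in addition that $b$ is bounded and holomorphic on $\Omega_r$. There is a
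holomorphic map $\gamma$ from a disc about $0\in\C$ to $\C^d$, real on the real
axis, with $\gamma(0)\in Z$ modulo $\Z^d$ and $b\circ\gamma=0$, such that for some
$q\ge1$ and $c>0$
\begin{equation}\label{jet}
\max_{0\le j\le q}\Big|\frac{d^j}{dt^j}\,b(\gamma(t)+h)\big|_{t=0}\Big|\ge c|h|,
\qquad h\in\T^d.
\end{equation}
\end{La}

\pf Take a path in $Z$ through all the $p_i$. Approximate it by a polynomial path
and apply the real analytic nearest point projection onto $Z$. This gives a real
analytic path $\gamma:[0,1]\to Z$ that passes as close to the $p_i$ as we wish.
Lift it to $\R^d$ and extend it holomorphically to a connected neighborhood of
$[0,1]$ on which $|{\rm Im}\,\gamma|<r/2$.

Since $b\circ\gamma=0$, the functions $G_h=b(\gamma+h)/|h|$, $h\ne0$, are
uniformly bounded on this neighborhood. By Lemma \ref{points},
$\max_{[0,1]}|G_h|\ge c/2$. If (\ref{jet}) failed for all $q$ and $c$, a sequence
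of these functions would converge locally uniformly to a function with zero
Taylor series at $0$. This contradicts the lower bound. \epf

Conditions such as (\ref{jet}) will be used through the next remark.

\begin{La}\label{taylor}
Let $G$ be a function on a real interval $I$ of length $\rho$ whose derivatives of
orders $0,\dots,q+1$ are bounded by $C$. Suppose that
$\max_{j\le q}|G^{(j)}|\ge c$ at some point of $I$. If $\rho$ is small in terms of
$q,c,C$, then $|G|\ge c'\rho^q$ on a subinterval of length $c'\rho^q$, where
$c'=c'(q,c,C)>0$.
\end{La}

\pf By the equivalence of norms on polynomials of degree at most $q$, the Taylor
polynomial of $G$ at that point has maximum modulus at least $c''\rho^q$ on $I$.
The remainder is $O(\rho^{q+1})$, and $G'$ is bounded. \epf

\section{Example}

\begin{Ex}\label{ex}
{\rm Let $d\ge3$ and $V(x)=z_1+\dots+z_d$, where $z_j=e^{2\pi ix_j}$. The range
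of $V$ is the disc $|E|\le d$. We claim that if $|E|<d$ and $|E|\notin\Z$, then
every component $Z$ of the zero set of $V-E$ is solitary.

The rank of $dV$ is less than two only where all the $z_j$ agree up to sign, and
there $|V|\in\Z$. So $Z$ is a manifold of dimension $d-2\ge1$. Suppose that $V=E$
on $Z+h$. With $\eta_j=e^{2\pi ih_j}$, this says that $\sum\eta_jz_j=E$ on $Z$. If
all the $\eta_j$ are equal, then $h=0$ because $E\ne0$.

Assume that they are not all equal. At each point of $Z$ the differential of
$\sum\eta_jz_j$ is a complex linear combination of $dV$ and $d\overline V$. Thus
\[
\eta_j=\beta+\beta'\,\overline z_j^{\,2},\qquad j=1,\dots,d,
\]
where $\beta$ and $\beta'\ne0$ depend on the point.

If the $\eta_j$ take at least three values, the map $w\mapsto\beta+\beta'w$
preserves the unit circle, so $\beta=0$. Then the ratios $z_j/z_1$ are constant on
$Z$, and $V=E\ne0$ forces $Z$ to be a point. If the $\eta_j$ take two values, then
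on $Z$ each $z_j$ equals $\pm u$ or $\pm v$, where $u,v$ are two of the
coordinates and the signs are constant. Hence $pu+p'v=E$ with integers $p,p'$,
both nonzero since $|E|\notin\Z$. This equation has finitely many unimodular
solutions. In both cases we contradict $\dim Z\ge1$.}
\end{Ex}

\section{Products, averages and minimum modulus}

We begin with a rough form of the avalanche principle.

\begin{La}\label{ap}
Let $0<\theta\le1/2$ and $s\ge2$. Let $P_1,\dots,P_s$ be matrices with
\[
\|P_j\|\le1,\qquad\|\Lambda^2P_j\|\le\theta^{10},\qquad
\|P_{j+1}P_j\|\ge\theta,
\]
and put $\beta_j=\|P_{j+1}P_j\|/\|P_j\|$.

{\rm(a)} If $|v|\le2$ and $|P_2P_1v|\ge\theta$, then the vectors
$v_j=P_j\cdots P_1v$ satisfy $|v_{j+1}|\ge\frac\theta2|v_j|$ for $1\le j<s$.

{\rm(b)} $\big|\log\|P_s\cdots P_1\|-\sum_{j=2}^{s-1}\log\beta_j\big|
\le s+\log(1/\theta)$.
\end{La}

\pf Since $\|P_j\|\ge\theta$, the second singular value of $P_j$ is at most
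$\theta^9$. So there is a unit vector $u_j$ with $\|\pi_{u_j}P_j\|=\|P_j\|$ and
$\|(I-\pi_{u_j})P_j\|\le\theta^9$. It follows that $|P_{j+1}u_j|$ differs from
$\beta_j$ by at most $\theta^8$.

Suppose that $|v_j|\ge\frac\theta2|v_{j-1}|$, as is the case for $j=2$. Then
$v_j/|v_j|$ is within $2\theta^8$ of $\C u_j$. Hence $|v_{j+1}|/|v_j|$ differs
from $\beta_j$ by at most $5\theta^8$. As $\beta_j\ge\theta$, we get by induction
\[
\tfrac12\beta_j\le|v_{j+1}|/|v_j|\le2\beta_j,\qquad2\le j<s.
\]
This proves (a). A unit vector $v$ with $|P_2P_1v|=\|P_2P_1\|$ gives the lower
bound for the norm in (b). If $w$ is any unit vector, the same estimates apply to
$v$ and to one of $v\pm w$. This gives the upper bound. \epf

\begin{La}\label{equi}
There are an integer $a_0=a_0(d,\tau)\ge1$ and a constant
$C=C(d,m,r,\kappa,\tau)$ with the following property. Let $n\ge2$,
$1\le\ell\le n$ and $s\ge n^{a_0}$ be integers. Let $\|F\|_r\le1$,
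$1\le\Theta\le8n$, and $w=\max\{\log\|F\|,-\Theta\}$. Then
\[
\Big|\sum_{j=0}^{s-1}w(x+j\ell\alpha)-s\int_{\T^d}w\Big|\le Cs,
\qquad x\in\T^d.
\]
\end{La}

\pf Truncating the Fourier series of $F$, we obtain a trigonometric polynomial
$\tilde F$ of degree at most $Cn$ with $\|F-\tilde F\|\le e^{-\Theta}$ on $\T^d$.
The function
\[
u=\tfrac12\log\big({\rm tr}\,\tilde F^*\tilde F+e^{-2\Theta}\big)
\]
satisfies $|u-w|\le C$ and $|u|\le Cn$. So it suffices to treat $u$.

Divide $\T^d$ into $Q^d$ equal cubes, where $Q=n^{2d+1}$. Let $y$ be a value that
$u$ does not take at any vertex. If a closed cube meets $\{u=y\}$, choose a face
of least dimension that meets it. This face has positive dimension. It contains in
its interior a whole component of the intersection of $\{u=y\}$ with the
coordinate subtorus through the face.

There are at most $CQ^{d-1}$ such subtori. In the variables $\cos2\pi x_i$,
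$\sin2\pi x_i$, each intersection is an algebraic set defined by equations of
degree at most $Cn$. An algebraic set in $\R^N$ defined by equations of degree at
most $K$ has at most $K(2K-1)^{N-1}$ components \cite{Mi}. Thus at most
$Cn^{2d}Q^{d-1}$ cubes meet $\{u=y\}$. Integration in $y$ shows that the
oscillations of $u$ on the cubes have sum at most $Cn^{2d+1}Q^{d-1}=CQ^d$.

Let $\mathcal D$ be the discrepancy of the $s$ points $x+j\ell\alpha$. Each
half-open cube contains $s(Q^{-d}+O(\mathcal D))$ of them, so the error to be
estimated is at most $Cs(1+nQ^d\mathcal D)$. By the Erd\H os--Tur\'an--Koksma
inequality \cite{DT} and (\ref{dio}), for every integer $H\ge1$
\[
\mathcal D\le\frac CH+\frac Cs\sum_{0<|\xi|_\infty\le H}
\Big|\sum_{j=0}^{s-1}e^{2\pi ij\ell\xi\cdot\alpha}\Big|
\le\frac CH+\frac{CH^d(nH)^\tau}{s}.
\]
Take $H=nQ^d$, and choose $a_0$ so that $n^{a_0}\ge H^{d+1}(nH)^\tau$. \epf

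The last estimate is classical.

\begin{La}\label{minmod}
Let $D$ be a disc of radius $\rho\le1/8$. Let $f$ be holomorphic, with
$|f|\le e^u$, on the concentric disc of radius $10\rho$. Suppose that
$|f(t_0)|\ge e^{u-Q}$ for some $t_0\in D$, and let $0<\omega<1$. Then
\[
\log|f|\ge u-3Q-2Q\log(1/\omega)
\]
on $D$, outside a union of at most $2Q$ discs of radius $\omega$.
\end{La}

\pf By Jensen's formula on $|t-t_0|<8\rho$, the function $f$ has at most $2Q$
zeros in $|t-t_0|<4\rho$. Divide $f$ by the Blaschke product of the latter disc
with these zeros. By Harnack's inequality, the quotient has modulus at least
$e^{u-3Q}$ for $|t-t_0|\le2\rho$. The Blaschke factor of a zero $\zeta$ has
modulus at least $|t-\zeta|/(8\rho)\ge|t-\zeta|$. \epf

\section{Cocycles close to rank one}

This section proves Theorem \ref{rankone}. After multiplying $R$ by a constant, we
may assume that $\|R\|_r\le1/2$. Take $\gamma$ and $q$ from Lemma \ref{arc}, put
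$x_0=\gamma(0)$, and fix an index $\iota$ with $Y_0(x_0)_\iota\ne0$. Let
$a=(a_0+1)^2$, let $T$ be a large integer, and suppose that
\[
\|M-R\|_r<e^{-100T}.
\]
Put $n_k=T^{a^k}$ and $\delta_k=e^{-n_k}$ for $k\ge-1$. For $k\ge0$ put
\[
\ell_k=n_k/T,\qquad\rho_k=n_k^{-2},\qquad\sigma_k=\delta_{k-1}^3,\qquad
\omega_k=\exp(-\log^2n_k).
\]
Constants, including those implied by $O(\cdot)$, do not depend on $T$, $k$ or
$M$. All inequalities are claimed for $T$ above a bound that does not depend on
$k$ or $M$. We use repeatedly that $\delta_k,\sigma_k,\omega_k$ are then smaller
than any fixed negative power of $n_k$.

Since $\|M\|_r\le1$ and $R$ has rank at most one,
\begin{equation}\label{basic}
\|M_j\|_r\le1,\qquad\|\Lambda^2M_{\ell_k}\|_r\le\delta_k^{100}.
\end{equation}
In particular, all the $M_j$ have a common Lipschitz constant on $\Omega_{r/2}$.
Also, deleting factors at either end of the product $M_j(z)$ does not decrease
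its norm.

Call $h\in\T^d$ {\em $k$-admissible} if $|h+j\alpha|\ge\sigma_k$ for
$1\le j<2\ell_k$. Set
\[
w_{k,i}=\max\{\log\|M_{i\ell_k}\|,-8n_k\}\quad(i=1,2),\qquad
\mu_k=\int_{\T^d}(w_{k,2}-w_{k,1}).
\]
Thus $|\mu_k|\le8n_k$.

\begin{Pn}\label{ind}
There are open discs $D_0\supset D_1\supset\cdots$ with real centers and radii
$\rho_k$, the first centered at $0$, and holomorphic maps
\[
\gamma_k:D_k\to\C^d,\qquad X_k,Y_k:U_k\to\C^m,
\]
where $\gamma_k$ is real on the real axis and $U_k$ is the
$2\sigma_k$-neighborhood of $\gamma_k(D_k)$ in $\C^d$, such that the following
holds. Put $\varphi_k=Y_k\tp X_k$ and $g_k(t)=d\varphi_k(\gamma_k(t))$.
\begin{itemize}
\item[\rm(i)] $\varphi_k\circ\gamma_k=0$, $(X_k)_1=1$ and
$(Y_k)_\iota=(Y_0)_\iota$. The derivatives of orders $0,1,2$ of $X_k-e_1$ and
$Y_k-Y_0$ on $U_k$, and those of orders $0,\dots,q+1$ of $\gamma_k-\gamma$ and
$g_k-g_0$ on $D_k$, are bounded by $\sum_{0\le j<k}\delta_j$.
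\item[\rm(ii)] For $z\in U_k$,
\[
\|(I-\pi_{X_k(z)})M_{\ell_k}(z-\ell_k\alpha)\|\le\delta_k^{90},\qquad
\|(I-\pi_{Y_k(z)})M_{\ell_k}(z)\tp\|\le\delta_k^{90}.
\]
\item[\rm(iii)] For each $k$-admissible $h$, some entry of
$M_{2\ell_k}(\gamma_k(t)+h)$, whose position does not depend on $t$, has modulus
at least $\delta_k$ for all $t\in D_k\setminus\cE_k(h)$. Here $\cE_k(h)$ is a
union of at most $n_k$ discs of radius $\omega_k$.
\item[\rm(iv)] $\mu_k/n_k\ge-\sum_{j=-1}^{k-1}n_j^{-1/2}\ge-1/4$.
\end{itemize}
\end{Pn}

We first note some consequences of (i) and (ii). By (i), all the $U_k$ lie in a
neighborhood of $x_0$ that shrinks to this point as $T\to\infty$. On $U_k$ the
norms $|X_k|$ and $|Y_k|$ are bounded above and below, and $\varphi_k$ has bounded
first and second derivatives. Differentiating in (\ref{jet}) at $h=0$ and using
(i), we get
\begin{equation}\label{trans}
\max_{j\le q}|g_k^{(j)}(t)h|\ge c|h|,\qquad t\in D_k,\ h\in\R^d.
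\end{equation}
Next, write $\ell=\ell_k$. By (ii), the matrices $M_\ell(z)$ and
$M_\ell(z-\ell\alpha)$ are within $\delta_k^{90}$ of $M_\ell(z)\pi_{Y_k}\tp$ and
$\pi_{X_k}M_\ell(z-\ell\alpha)$, which have rank at most one. Multiplying these,
we find for $z\in U_k$
\begin{equation}\label{angle}
\|M_{2\ell}(z-\ell\alpha)\|=
\frac{|\varphi_k(z)|}{|X_k(z)|\,|Y_k(z)|}\,
\|M_\ell(z)\|\,\|M_\ell(z-\ell\alpha)\|+O(\delta_k^{90}).
\end{equation}

\noindent{\bf Proof of Proposition \ref{ind}.} For $k=0$ take $\gamma_0=\gamma$,
$X_0=e_1$ and the given $Y_0$. Then $\varphi_0=b$ and $\ell_0=1$, so (i) and (ii)
are clear. Moreover,
\begin{equation}\label{two}
\|M_2(z)-b(z+\alpha)e_1Y_0(z)\tp\|\le2\delta_0^{100}.
\end{equation}
Let $|h+\alpha|\ge\sigma_0$. By Lemmas \ref{arc} and \ref{taylor}, there is a real
$t_0\in D_0$ with $|b(\gamma(t_0)+h+\alpha)|\ge c\rho_0^q\sigma_0$. So some entry
of $M_2(\gamma(t_0)+h)$ has modulus at least $\sigma_0^2$. Lemma \ref{minmod},
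with $u=0$ and $Q=6T^{1/a}$, gives (iii). Also, (\ref{two}) implies
$w_{0,2}(x)\ge\log|b(x+\alpha)|-C$. The function $\log|b|$ is integrable, because
$b$ is analytic and not identically zero. Hence $\mu_0\ge-C$, which gives (iv).

Now assume (i)--(iv) at level $k$. We drop the index $k$ from
$n,\ell,\delta,\rho,\sigma,\omega,\mu$, and use a prime for level $k+1$. Put
\[
s=n^{a-1}=n'/n=\ell'/\ell .
\]

\noindent{\em Step 1: growth of long products.} Call $x\in\T^d$ {\em good} if
$\|M_{2\ell}(x)\|\ge\delta^8$. Let $p$ be an integer with $n^{a_0}\le p\le3s$. By
Lemma \ref{ap}(b) with $\theta=\delta^8$, and Lemma \ref{equi} applied to
$w_{k,1}$ and $w_{k,2}$,
\begin{equation}\label{growth}
\log\|M_{p\ell}(x)\|=p\mu+O(p)\quad
\mbox{if $x+j\ell\alpha$ is good for $0\le j\le p-2$.}
\end{equation}

For real $t$ the map $h\mapsto\gamma_k(t)+h$ preserves measure. Average over the
real diameter of $D_k$ and use (iii). We find that the set of points that are not
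good has measure at most
\begin{equation}\label{meas}
C\ell\sigma^d+n\omega/\rho .
\end{equation}
This is smaller than any fixed negative power of $n$. Since $\mu\ge-n/4$, it
follows from (\ref{growth}) that
\begin{equation}\label{mean}
\int_{\T^d}\max\{\log\|M_{p\ell}\|,-\Theta\}=p\mu+O(p),
\qquad pn\le\Theta\le8pn.
\end{equation}
The cases $p=s$ and $p=2s$, with $\Theta=8n'$, give $\mu'=s\mu+O(s)$. This proves
(iv) at level $k+1$.

Next take $p=n^{a_0}$ and $\Theta=pn$, and let $w$ be the integrand in
(\ref{mean}). Split $M_{2\ell'}(x)$ into $2s/p$ blocks of length $p\ell$. By the
choice of $a$ we have $2s/p\ge(pn)^{a_0}$. So Lemma \ref{equi}, with $pn$ and
$p\ell$ in place of $n$ and $\ell$, gives for every $x\in\T^d$
\[
\log\|M_{2\ell'}(x)\|\le\sum_{0\le j<2s/p}w(x+jp\ell\alpha)\le2s\mu+Cs.
\]
The right side is $O(n')$. By (\ref{basic}) and the three lines theorem, the same
bound holds at $z\in\Omega_{r/2}$ with an additional term $Cn'|{\rm Im}\,z|$.
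Therefore
\begin{equation}\label{upper}
\log\|M_{2\ell'}(z)\|\le2s\mu+Cs\qquad\mbox{if }|{\rm Im}\,z|\le1/n'.
\end{equation}

\noindent{\em Step 2: the new disc and the new directions.} By (\ref{dio}), the
points $j\ell\alpha$ with $-s\le j\le s-2$, $j\ne-1$, are $k$-admissible. Their
exceptional sets consist of at most $2n'$ discs of radius $\omega<\rho'$. The disc
$D_k$ contains more than $2n'$ discs of radius $20\rho'$ whose centers are real
and $50\rho'$ apart. One of these, say $D^*$, misses all the exceptional discs.
Let $D_{k+1}$ be the concentric disc of radius $\rho'$.

Let $W\subset U_k$ be the $\delta^2$-neighborhood of $\gamma_k(D^*)$. For $z\in W$
and each $j$ as above, the entry of $M_{2\ell}(z+j\ell\alpha)$ provided by (iii)
has modulus at least $\delta/2$. Let $v$ be the basis vector corresponding to the
column of this entry for $j=-s$. Apply Lemma \ref{ap}(a), with $\theta=\delta/2$,
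to the $s$ blocks of length $\ell$ in $P=M_{\ell'}(z-\ell'\alpha)$. In the
notation of that lemma,
\[
Pv=M_\ell(z-\ell\alpha)v_{s-1},\qquad|Pv|\ge\tfrac\delta4|v_{s-1}|,\qquad
|Pv|\ge\delta^{2s}=(\delta')^2 .
\]
By (ii), the sine of the angle between the lines $\C Pv$ and $\C X_k(z)$ is at
most $4\delta^{89}$. We may therefore define $X_{k+1}(z)$ as the multiple of $Pv$
with first coordinate $1$. It is holomorphic on $W$, and
$|X_{k+1}-X_k|\le C\delta^{89}$ there. For any unit vector $u$, (\ref{basic})
gives $|Pu\wedge Pv|\le(\delta')^{100}$. Hence
\[
\|(I-\pi_{X_{k+1}(z)})P\|\le(\delta')^{98}.
\]

Apply the same argument to $M_{\ell'}(z)\tp$, using the row of the entry for
$j=s-2$ and the normalization $(Y_{k+1})_\iota=(Y_0)_\iota$. It yields $Y_{k+1}$
on $W$ with $|Y_{k+1}-Y_k|\le C\delta^{89}$. The inequalities in (ii) at level
$k+1$ now hold throughout $W$.

Let $W'$ be the $(\delta^2/2)$-neighborhood of $\gamma_k(D^*)$. By Cauchy's
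estimates, the derivatives of orders $0,1,2$ of $X_{k+1}-X_k$, $Y_{k+1}-Y_k$ and
$\varphi_{k+1}-\varphi_k$ are $O(\delta^{85})$ on $W'$.
\medskip

\noindent{\em Step 3: the new curve.} The set $W'$ is invariant under complex
conjugation. With $\varphi^*(z)=\overline{\varphi_{k+1}(\overline z)}$, define
\[
\Phi=\Big(\frac{\varphi_{k+1}+\varphi^*}2,\
\frac{\varphi_{k+1}-\varphi^*}{2i}\Big):W'\to\C^2 .
\]
This map is holomorphic and is real at real points. We have
$\Phi\circ\gamma_k=O(\delta^{89})$ on $D^*$. Fix a real $d\times2$ matrix $J$ that
is a right inverse of the differential of $({\rm Re}\,b,{\rm Im}\,b)$ at $x_0$. By
(i) and Step 2, $\|d\Phi\,J-I\|\le1/2$ on $W'$. So for $t\in D^*$ the map
\[
y\mapsto y-\Phi(\gamma_k(t)+Jy)
\]
is a contraction of the ball $|y|\le\delta^{85}$ in $\C^2$. Its fixed point
$y(t)$, the limit of the iterates of $0$, is holomorphic in $t$ and real for real
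$t$. Put $\gamma_{k+1}=\gamma_k+Jy$. Then on $D^*$
\begin{equation}\label{close}
\varphi_{k+1}\circ\gamma_{k+1}=0,\qquad
|\gamma_{k+1}-\gamma_k|\le\delta^{80},\qquad|g_{k+1}-g_k|\le\delta^{80}.
\end{equation}
By Cauchy's estimates in $t$, the derivatives of the last two differences, up to
order $q+1$, are at most $\delta$ on the concentric disc of radius $10\rho'$.
Since $\sigma'=\delta^3$, we have $U_{k+1}\subset W'$. This proves (i) and (ii) at
level $k+1$.
\medskip

\noindent{\em Step 4: a large product on each translate.} Let $h$ be
$(k+1)$-admissible. We claim that for some real $t_0\in D_{k+1}$
\begin{equation}\label{lower}
\log\|M_{2\ell'}(\gamma_{k+1}(t_0)+h)\|\ge2s\mu-Cs.
\end{equation}
Two observations will be used. First, any $5s$ sets of the form $\cE_k(\tilde h)$
cover a part of the real axis of length at most $10n'\omega$, which is smaller
than any fixed power of $\rho'$. Second, by (\ref{close}),
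\begin{equation}\label{half}
\|M_{2\ell}(\gamma_{k+1}(t)+\tilde h)\|\ge\delta/2
\end{equation}
whenever $\tilde h$ is $k$-admissible and $t\in D_{k+1}\setminus\cE_k(\tilde h)$.

Suppose first that $|h+j\alpha|\ge\sigma$ for all $1\le j<2\ell'$. Then the points
$h+i\ell\alpha$, $0\le i\le2s-2$, are $k$-admissible. Choose a real
$t_0\in D_{k+1}$ outside their exceptional sets. Now (\ref{half}) and
(\ref{growth}) give (\ref{lower}).

Otherwise there is $j_*$ with $1\le j_*<2\ell'$ such that $h_*=h+j_*\alpha$
satisfies
\[
\delta^3=\sigma'\le|h_*|<\sigma .
\]
We regard $h_*$ as a short vector in $\R^d$. By (\ref{dio}), the points
$h_*+i\ell\alpha$ with $|i|\le2s$, $i\ne-1$, are $k$-admissible. By (\ref{trans})
and Lemma \ref{taylor}, there is a real $t_0\in D_{k+1}$ outside their exceptional
sets with
\[
|g_k(t_0)h_*|\ge c(\rho')^q|h_*|.
\]
Put $z=\gamma_{k+1}(t_0)+h_*\in U_k$. By (\ref{half}), the points $z+i\ell\alpha$
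are good for these $i$. The cases $i=0$ and $i=-2$ also show that $\|M_\ell(z)\|$
and $\|M_\ell(z-\ell\alpha)\|$ are at least $\delta/2$. Taylor's formula at
$\gamma_k(t_0)$ gives
\[
|\varphi_k(z)|\ge c(\rho')^q|h_*|-C|h_*|^2-C\delta^{80}\ge\delta^4 .
\]
By (\ref{angle}), $\|M_{2\ell}(z-\ell\alpha)\|\ge c\delta^6$. So the point with
$i=-1$ is good as well.

Let $i_0=-\lceil j_*/\ell\rceil$. We can now apply (\ref{growth}) with
$x=z+i_0\ell\alpha$ and $p=2s+1$. The product in (\ref{lower}) is obtained from
$M_{p\ell}(x)$ by deleting factors at the ends. Since $|\mu|\le8n\le8s$, this
proves (\ref{lower}).
\medskip

\noindent{\em Step 5: the new exceptional sets.} Let $f(t)$ be the entry of
$M_{2\ell'}(\gamma_{k+1}(t)+h)$ of largest modulus at $t_0$. On the disc of radius
$10\rho'$ concentric with $D_{k+1}$ we have
$|{\rm Im}\,\gamma_{k+1}|\le C\rho'\le1/n'$. By (\ref{upper}) and (\ref{lower}),
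Lemma \ref{minmod} applies with $u=2s\mu+Cs$ and $Q=O(s)$. Thus, on $D_{k+1}$ and
outside at most $Cs\le n'$ discs of radius $\omega'$,
\[
\log|f|\ge2s\mu-Cs\log^2n'\ge-\frac{n'}2-Cn'\,\frac{\log^2n}{n}\ge-n'.
\]
This is (iii) at level $k+1$, and the induction is complete. \epf

\noindent{\bf Proof of Theorem \ref{rankone}.} Let $t$ be the center of $D_{k+1}$,
and put $x=\gamma_k(t)$, $\ell=\ell_k$. Then $x$ is real and $\varphi_k(x)=0$. By
Step 2, with $j=0$ and $j=-2$, both $\|M_\ell(x)\|$ and
$\|M_\ell(x-\ell\alpha)\|$ are at least $\delta_k/2$. Hence (\ref{angle}) gives
\[
\|M_{2\ell}(x-\ell\alpha)\|\le
C\delta_k^{88}\|M_\ell(x)\|\,\|M_\ell(x-\ell\alpha)\|.
\]
Taking $k$ large, we obtain (\ref{drop}).

By (\ref{meas}), $(2\ell_k)^{-1}\log\|M_{2\ell_k}\|\ge-4T$ on a set whose measure
tends to $1$. By Kingman's theorem these functions converge to $L_1(M)$ almost
everywhere, so $L_1(M)\ge-4T$. On the other hand, (\ref{basic}) gives
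$L_1(M)+L_2(M)\le-100T$. Thus $L_1(M)>L_2(M)$. \epf

\section{Arbitrary homotopy classes}

Let $\Delta_\nu(B)$ denote the leading principal $\nu\times\nu$ minor of $B$.

\begin{La}\label{classes}
Let $d\ge3$. Every homotopy class of maps $\T^d\to SL(m,\C)$ contains the
restriction of a holomorphic map $B:\C^d/\Z^d\to SL(m,\C)$ such that, for each
$1\le\nu<m$, the zero set of $\Delta_\nu(B)$ in $\T^d$ has a solitary component.
\end{La}

\pf By Grauert's Oka principle \cite{Gr}, every continuous map from a Stein
manifold to a complex Lie group is homotopic to a holomorphic map. So the class
contains a map $B^0$ that is holomorphic on $\C^d/\Z^d$. We may assume that
$B^0(0)=I$. Cutting off $\log B^0$ near $0$, we obtain a smooth map in the same
class that equals $I$ on a small ball, without changing the zero sets
$N_\nu\subset\T^d$ of the minors $\Delta_\nu(B^0)$. Inside that ball choose
disjoint open balls $O_1,\dots,O_{m-1}$.

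The proper analytic subset $N_\nu$ is a countable union of submanifolds of
dimension at most $d-1$. Since $(d+1)(d-1)+d<(d+1)d$, the tuples
$(y_0-h,\dots,y_d-h)$ with $y_i\in N_\nu$ and $h\in\T^d$ form a null set. We can
therefore pick $d+1$ distinct points of $O_\nu$ that no translation moves
simultaneously into $N_\nu$.

Take a smooth function $b_\nu$, equal to $1$ outside a compact subset of $O_\nu$,
whose zero set is a regular $(d-2)$-sphere $Z_\nu$ through these points. To
construct it, start from $\psi(|x|)+ix_1\chi(x)$ in coordinates centered in
$O_\nu$. Here $\psi$ is real, equals $-1$ near $0$ and $1$ near the radius of
$O_\nu$, and has a single zero, which is simple. The real cutoff $\chi$ equals $1$
near the corresponding sphere. Then compose with a compactly supported
diffeomorphism of $O_\nu$.

Let $\chi_\nu\in C_c^\infty(O_\nu)$ equal $1$ on the support of $b_\nu-1$. On
$O_\nu$ insert, in rows and columns $\nu$ and $\nu+1$, the block
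\[
\begin{pmatrix}b_\nu&\chi_\nu\\ b_\nu-1&1\end{pmatrix}=
\begin{pmatrix}1&\chi_\nu\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\ b_\nu-1&1\end{pmatrix}.
\]
The resulting smooth map $B^1$ is homotopic to $B^0$, and the zero set of
$\Delta_\nu(B^1)$ is the disjoint union of $Z_\nu$ and $N_\nu$. Since $d\ge3$, the
sphere $Z_\nu$ is connected. No translate of it lies in $N_\nu$, by the choice of
the points. No nonzero translate of it lies in $Z_\nu$, which is a compact subset
of a small ball. So $Z_\nu$ is solitary.

The null-homotopic map $(B^0)^{-1}B^1$ is a finite product of exponentials of
smooth traceless matrix functions. Approximate these functions by traceless
trigonometric polynomials. This gives a holomorphic map $B$ in the same class, as
$C^1$-close to $B^1$ on $\T^d$ as we wish. Lemma \ref{points} completes the proof.
\epf

\noindent{\bf Proof of Theorem \ref{main}.} Take $B$ from Lemma \ref{classes}. For
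$\lambda>1$ put
\[
A^\lambda={\rm diag}(\lambda^{m-1},\lambda^{m-3},\dots,\lambda^{1-m})\,B,
\]
which is homotopic to $B$. Order the standard basis of $\Lambda^\nu\C^m$ so that
$e_1\wedge\dots\wedge e_\nu$ comes first. As $\lambda\to\infty$, the function
$\lambda^{-\nu(m-\nu)}\Lambda^\nu A^\lambda$ converges uniformly on $\Omega_r$.
Its limit $R^\nu$ is obtained from $\Lambda^\nu B$ by replacing all rows but the
first by zeros. That row never vanishes, and its first entry is $\Delta_\nu(B)$.
So Theorem \ref{rankone} applies to $R^\nu$.

Fix a large $\lambda$. For every $A$ close enough to $A^\lambda$ and every
$1\le\nu<m$, the cocycle $M=\lambda^{-\nu(m-\nu)}\Lambda^\nu A$ satisfies the
conclusions of that theorem. First,
\[
L_\nu(A)-L_{\nu+1}(A)=L_1(M)-L_2(M)>0,
\]
so the Lyapunov spectrum of $A$ is simple. Second, suppose that $A$ is
$\nu$-dominated. Then the angle between $F^+$ and $F^-$ is bounded below, and each
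singular value of $A_n(x)|_{F^-}$ is at most $C$ times each singular value of
$A_n(x)|_{F^+}$. Hence $\|M_n(x)\|$ is comparable, uniformly in $n$ and $x$, to the
norm of the restriction of $M_n(x)$ to the invariant line $\Lambda^\nu F^+(x)$.
The latter norm is multiplicative along orbits. This contradicts (\ref{drop}).
\epf

\section{Non-selfadjoint Schr\"odinger operators}

Let $V$ be a bounded holomorphic function on $\Omega_r$. For $\lambda\in\C$ and
$x\in\T^d$, consider the operator
\[
(H_{\lambda,x}u)_j=u_{j+1}+u_{j-1}+\lambda V(x+j\alpha)u_j,
\qquad u\in\ell^2(\Z).
\]

\begin{Tm}
Let $\alpha$ be Diophantine, and let $K\subset\C$ be a compact set such that the
zero set of $V-E$ in $\T^d$ has a solitary component for each $E\in K$. If
$|\lambda|$ is large enough, then $\lambda K$ lies in the interior of the spectrum
of $H_{\lambda,x}$ for every $x$.
\end{Tm}

\pf The transfer matrix of the equation $H_{\lambda,x}u=\lambda E'u$ is conjugate,
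by the constant matrix ${\rm diag}(1,\lambda^{-1})$, to
\[
\lambda\begin{pmatrix}E'-V&-1\\ \lambda^{-2}&0\end{pmatrix}.
\]
Apply Theorem \ref{rankone} with $Y_0\tp=(E-V,-1)$, $E\in K$. By compactness, for
all large $|\lambda|$ and all $E'$ in a fixed neighborhood of $K$, the transfer
cocycle has property (\ref{drop}). So it is not uniformly hyperbolic.

A continuous $SL(2,\C)$ cocycle over a homeomorphism of a compact metric space
that is not uniformly hyperbolic has a nonzero bounded orbit; see, e.g.,
\cite{DFLY}. Thus the equation has a nonzero bounded solution for some phase.
Truncations of this solution give finitely supported unit vectors $u$ for which
$\|(H_{\lambda,x}-\lambda E')u\|$ is arbitrarily small at that phase. Every orbit
of the translation is dense, so shifts of these vectors serve for all $x$. Hence
$\lambda E'$ belongs to the spectrum. \epf

By Example \ref{ex}, the theorem applies to $V(x)=\sum_{j=1}^de^{2\pi ix_j}$,
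$d\ge3$, and to any compact subset $K$ of $\{E:|E|<d,\ |E|\notin\Z\}$.

\end{document}
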